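# The Regularity of a Siegel Disk and its Rotation Number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buff and Chéritat [BC] constructed, by perturbation, quadratic Siegel disks whose boundaries have a prescribed regularity. They asked whether a Lipschitz boundary must be $C^1$. We answer this question, and we read the regularity of the boundary from the rotation number. Let $q_n$ be the denominators of its convergents and let
$$A_n=\prod_{j>n}(q_j/q_{j+1})^{q_n/q_j}.$$
The boundary of a quadratic Siegel disk has finite length if and only if $\sum A_n^2<\infty$. It is a $C^k$ curve if and only if $\sum q_n^{k-1}A_n<\infty$. For non-integer $s>1$, the linearizing map is $C^s$ if and only if $q_n^{s-1}A_n$ is bounded.

The first part estimates, for every rational map, the largest disks on which the dynamics can be linearized up to order $q_n$. The second part deduces a lacunary expansion of the linearizing map, and the criteria above. It also shows that, for all rational maps, a $C^{k-1,1}$ Siegel boundary is $C^k$, and that a Siegel boundary is either a chord-arc curve or twisting almost everywhere.

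---

**Notations.** $P$ is a rational map of degree at least $2$, with a Siegel disk $\Delta$ of period $\ell$ and rotation number $\theta$. We put $f=P^\ell$ and $\lambda=e^{2\pi i\theta}$. The number of distinct critical points of $P$ with infinite orbit is $\nu\ge1$. For a quadratic polynomial, or for $z^d+c$, we have $\nu=1$.

We place the center of $\Delta$ at $0$, and another preimage of $P(0)$ at $\infty$. Then $f(\infty)=0$ and $\Delta$ is bounded. The conformal map $\phi:\mathbb D\to\Delta$ fixes $0$ and satisfies $f(\phi(z))=\phi(\lambda z)$. We put
$$b=\log\frac{\phi'}{\phi'(0)},\qquad \alpha_n=\frac{q_n}{q_{n+1}},\qquad T_n=\sum_{j>n}\frac1{q_j}\log\frac1{\alpha_j},\qquad A_n=e^{-q_nT_n},$$
where $p_n/q_n$ are the convergents of $\theta$.

*Univalent* means injective and holomorphic with values in $\mathbb C$. An open set is *$N$-regular* if $f,\dots,f^N$ are univalent on it. Constants $c,C>0$ do not depend on $n$ and may change from line to line. The integer $n$ is always large.

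**Reminder.** We have $1/(2q_{n+1})<|q_n\theta-p_n|<1/q_{n+1}$ and $\sum_{j\ge n}1/q_j\le 4/q_n$. The points $j\theta$, $0\le j<q_n$, are $1/(2q_n)$-separated modulo $1$.

Smooth Siegel boundaries were found by Pérez-Marco for germs, and by Avila, Buff and Chéritat [ABC] for quadratic polynomials. These constructions, like those of [BC], do not tell which rotation numbers give which regularity. The known arithmetic results concern other properties. For the size of the disk, see [Y], [BC2], and [CC] for a finer estimate in high type. For the Jordan property, see [PZ], [SY] and the preprint [BT], which uses the a priori bounds of [DL]. Graczyk and Jones [GJ] proved that a Siegel quasicircle through a critical point has dimension greater than $1$.

Our argument uses no renormalization theory. The work closest to it in method is Geyer's proof [G] that $\theta$ is a Brjuno number (see [DLZ] for polynomials). Geyer uses weighted averages of iterates, and he plays the $O(q_n)$ critical values of $f^{q_n}$ against inverse branches close to the identity. We use both ideas. Regularity requires an error $O(1/q_n)$ in the logarithm of the radius, and a lower bound on the resonant coefficients. These are the new estimates.

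The following lemma is a weak form of [G, Lemma 2.1].

**Lemma 1.** *Let $q=q_n$. There are complex weights $\omega_j$, $0\le j<8q$, with $\sum|\omega_j|\le2$, $\sum\omega_j=1$, and $\sum\omega_j\lambda^{jk}=0$ for $0<k<q$.*

**Proof.** Let $W(x)=\sum w_jx^j=\big((1+x+\dots+x^{4q-1})/4q\big)^2$. By separation, the off-diagonal entries of each column of the matrix $(W(\lambda^{k-m}))_{0\le k,m<q}$ have moduli of sum at most $2\sum_{i\geq1} (4i)^{-2}<1/2$. So the system $\sum_m x_mW(\lambda^{k-m})=\delta_{k0}$ has a solution with $\sum|x_m|\le2$. Take $\omega_j=w_j\sum_mx_m\lambda^{-jm}$. ∎

# Part 1. Approximate linearizations

We write $q=q_n$ and $\alpha=\alpha_n$. The *lift* at depth $t$ of a map $\psi$ is
$$\Psi(w)=\psi(e^{t+iw/q}),$$
and $y$ always stands for $\operatorname{Im}w$. The lift has period $2\pi q$. The disk $e^t\mathbb D$ corresponds to $y>0$, and multiplication by $\lambda^j$ to translation by $\tau_j=2\pi qj\theta$. We have
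$$\tau_j=2\pi jp_n+j\eta/q,\qquad \pi\alpha<|\eta|<2\pi\alpha .$$
Modulo $2\pi q$, the points $\tau_0,\dots,\tau_{q-1}$ are $\pi$-separated and $3\pi$-dense, and $\tau_{q_{n-1}}\equiv\beta$ with $\pi<|\beta|<2\pi$. The operator
$$\Pi u(w)=\frac1q\sum_{0\le j<q}u(w+2\pi jp_n)$$
keeps the terms $e^{imw}$, $m\in\mathbb Z$, of a function of period $2\pi q$.

Call $\Psi$ *tame* on a region if it is holomorphic there with $\Psi'\neq0$ and $|\Psi''/\Psi'|\le1/100$. If $\psi$ is univalent on $e^t\mathbb D$, Koebe's theorem gives $|\Psi''/\Psi'|\le C(1/y+1/q)$. So $\Psi$ is tame on $y>C$.

**Lemma 2.** *Let $\psi_1,\psi_2$ have a simple zero at $0$, with $\psi_1-\psi_2=O(z^{q+1})$. Assume that their lifts are tame on $y>0$. Then on $y>C$ we have $\Psi_2=\Psi_1\circ(\mathrm{id}+u)$, where $u$ is holomorphic, has period $2\pi q$, and satisfies $|u|\le Ce^{-y}$.*

**Proof.** As a function of $z$, $g=\log(\Psi_2'/\Psi_1')$ vanishes to order $q$. Moreover $|dg/dw|\le1/50$. The Schwarz lemma gives $|dg/dw|\le e^{-y}/50$, hence $|g|\le e^{-y}/50$. Integrate $\Psi_2'-\Psi_1'$ along the vertical half-line above $w$, on which $|\Psi_1'|$ grows at most at the exponential rate $1/100$. This gives $|\Psi_2(w)-\Psi_1(w)|\le 2e^{-y}|\Psi_1'(w)|$. Since $\Psi_1$ is univalent on $B(w,1)$, Koebe's theorem gives $u$. ∎

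**Definition.** A *chart of level $n$ and depth $t$* is a map $\psi$ on $e^t\mathbb D$ such that $\psi=\phi+O(z^{q_n+1})$ and $\psi,f\psi,\dots,f^{q_n}\psi$ are univalent. Let $t_n$ be the supremum of the depths of charts of level $n$.

The map $\phi$ is a chart of depth $0$ and of every level, and $t_n\ge t_{n+1}\ge0$. The image of a chart of depth $t\ge0$ contains a fixed ball about $0$. Since $f$ is injective on this image and $f(\infty)=0$, the image omits a fixed neighborhood of $\infty$. So $t_n$ is finite and, by normality, is the depth of a chart $\psi_n$. The maps $\psi_n$ converge to $\phi$. Since $\Delta$ is a maximal rotation domain, $t_n\to0$.

For a chart, Lemma 2 applied to $\psi(\lambda^jz)$ and $f^j\psi$ gives, on $y>C$,
$$f^j\Psi=\Psi\circ F_j,\qquad F_j=\mathrm{id}+\tau_j+u_j,\qquad |u_j|\le Ce^{-y}\qquad(0\le j\le q).\tag{1}$$
The maps $F_j$ commute for large $y$, hence on $y>C$. They are injective there, because $|u_j'|<1/2$. We put $E=u_q$ and $H=\mathrm{id}+\eta+E$, so that $f^q\Psi=\Psi\circ H$.

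**Lemma 3.** *(a) If $\psi=\phi+O(z^{q+1})$ and the lifts at depth $t$ of $\psi,\dots,f^q\psi$ are tame on $y>0$, then $t_n\ge t-C/q$.*

*(b) For a chart and $0<j<\ell$, the sets $\Psi(\{y>C\})$ and $P^j\Psi(\{y>C\})$ are disjoint.*

**Proof.** (a) Formula (1) only uses tameness. Consider the vector field $\xi(z)=i(f^{q_{n-1}}(z)-z)/\beta$. By (1) and tameness, its pullback by $\Psi$ differs from the constant $i$ by at most $1/2$ on $y>C$. Its trajectories therefore exist for all positive times and go to $i\infty$. Their images are trajectories of $\xi$ tending to $0$.

If two trajectories have the same image at time $0$, they have the same image at all later times. As $\psi$ is injective near $0$, they coincide modulo $2\pi q$. Also $\Psi\neq0$, since $\xi(0)=0$. So $\psi$ is univalent on $e^{t-C/q}\mathbb D$. By (1), so are the maps $f^j\psi$ after increasing $C$.

(b) The maps $P^j\psi$ and $P^{j+1}\psi$ are injective because $f\psi$ is. If $P^j\psi(z)=\infty$, then $P^{j+1}\psi(z)=P(0)$ is a point of the cycle, fixed by $f$. For $z\ne0$ in the region $y>C$, injectivity then makes $z$ a fixed point of $\psi^{-1}f^{q_{n-1}}\psi$, which (1) forbids. Also $P^j(0)\neq\infty$. So $P^j\Psi$ is tame on a region $y>C$. The computation in (a) shows that trajectories of $\xi$ starting in its image tend to $P^j(0)\ne0$. ∎

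**Lemma 4.** *If a chart of level $n$ and depth $t$ satisfies $|E|\le\alpha/20$ on $y>a$, with $a\ge C$, then $t_{n+1}\ge t-(a+C)/q$.*

**Proof.** For $j=mq+k<9q_{n+1}$ with $0\le k<q$, put $F_j=F_k\circ F_q^m$. It is defined on $y>a+1$, where $|F_j-\mathrm{id}-\tau_j|\le1$. With the weights of level $n+1$, let $G=\sum\omega_j(F_j-\tau_j)$. Then $|G-\mathrm{id}|\le2$. By Cauchy's estimate, $G^{-1}$ is defined on $y>a+C$.

For large $y$ the lift of $\phi$ is $\Psi\circ h$, where $h=\mathrm{id}+\sum_{k\ge1}h_ke^{ikw/q}$ and $F_j\circ h=h(\cdot+\tau_j)$. By Lemma 1, $G\circ h-\mathrm{id}$ has no term with $k<q_{n+1}$. So $\Psi\circ G^{-1}$ is the lift of a map $\phi+O(z^{q_{n+1}+1})$. This map is a chart of level $n+1$, because $f^j\Psi G^{-1}=\Psi F_jG^{-1}$. ∎

Put $\sigma=\sigma_n=e^{-q_n(t_n-t_{n+1})}\le1$. Lemma 4, with $a=\log(1/\alpha)+C$, gives the Yoccoz-type inequality
$$\sigma_n\ge c\,\alpha_n.\tag{2}$$
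The opposite inequality will come from the maximality of $t_n$, through the next two lemmas.

**Lemma 5 (extension).** *Fix a large enough constant $L$. For every $T$ there is $R$ such that the following holds for large $n$. If a chart of level $n$ has depth $t$, and $B(\Psi(w_0),R|\Psi'(w_0)|)$ is $10q$-regular for one point $w_0$ on the line $y=L$, then $t_n\ge t+T/q$.*

**Proof.** Apply Koebe's theorem to $f^j$ on this ball, for $j<q$. Every point $w$ of the line $y=L$ is within distance $11$ of some $F_j(w_0)$, modulo $2\pi q$. By tameness, $B_w=B(\Psi(w),cR|\Psi'(w)|)$ is $9q$-regular for all such $w$, once $R$ is large.

By (1), the domain $\psi(e^{t-C/q}\mathbb D)$ is $8q$-regular. Define $\kappa$ on it by $\kappa(0)=0$ and
$$\kappa'=\frac1{\phi'(0)}\exp\sum_j\omega_j\log\big(\lambda^{-j}(f^j)'\big),\tag{3}$$
with the weights of level $n$ and logarithms vanishing at $0$. We have $\log(\lambda^{-j}(f^j)')(\phi(z))=b(\lambda^jz)-b(z)$. Hence $\kappa\phi$, and therefore $\kappa\psi$, equals $z+O(z^{q+1})$.

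Moreover $(\kappa\Psi)''/(\kappa\Psi)'=\sum\omega_j(f^j\Psi)''/(f^j\Psi)'$, so $\kappa\Psi$ is tame on $y>C$. By Lemma 2, $\kappa\Psi(w)=e^{t+iG(w)/q}$ with $G=\mathrm{id}+O(e^{-y})$. As $L$ is large, $\widetilde\Psi=\Psi\circ G^{-1}$ is defined on $y>L-2$. It is the lift of a map $\phi+O(z^{q+1})$, and $\kappa\widetilde\Psi(w)=e^{t+iw/q}$.

Let $w$ be on the line $y=L$. Formula (3) continues the germ of $\kappa$ at $\Psi(w)$ to $B_w$. On the concentric half ball, $|\kappa''/\kappa'|\le C/(R|\Psi'(w)|)$. So $\kappa$ is univalent on a concentric ball of comparable radius. By Koebe's theorem, its image contains the ball of center $\kappa\Psi(w)$ and radius $cR|\kappa\Psi(w)|/q$. For $q\ge R$, inverting $\kappa$ thus continues $\widetilde\Psi$ to a univalent map $B(w,cR)\to B_w$.

These continuations agree with $\widetilde\Psi$ and with each other, because the overlaps are convex and meet the line $y=L$. So $\widetilde\Psi$ extends to $y>L-cR$. For $j\le q$, the map $f^j\widetilde\Psi$ is univalent on each $B(w,cR)$. If $R$ is large, it is therefore tame on the strip $|y-L|\le cR/2$. By the maximum principle it is also tame above the strip. Lemma 3(a) gives $t_n\ge t+(cR/2-L-C)/q$. ∎

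From now on $L$ is fixed and $w_k=2\pi k+iL$, for $0\le k<q$.

**Lemma 6 (flat charts are not maximal).** *Along a sequence $n\to\infty$, consider charts of level $n$ and depth $t=t(n)\ge0$. Assume that there are $\epsilon_n\to0$ such that, for at least $q/2$ indices $k$,*
$$|(f^q)'\circ\Psi-1|\le\epsilon_n\quad\text{on }B(w_k,1).$$
*Then $q(t_n-t)\to\infty$.*

**Proof.** We may pass to subsequences freely. Put $x_k=\Psi(w_k)$ and $s_k=|\Psi'(w_k)|$. The balls $B(x_k,s_k/4)$ are disjoint, and $|x_k|\ge c$.

*Step 1: $\max_ks_k\to0$.* Otherwise a fixed ball $B$ lies in $\Psi(B(w_k,1/2))$ for infinitely many $n$, with $k=k(n)$. By (1) and the separation of the $\tau_j$, the sets $f^j(B)$, $j<q_n$, are disjoint. So all iterates of $B$ are disjoint. But by tameness, the sets $f^{q_{n-1}}(B)$ contain balls of a fixed radius, and they lie in a fixed bounded set. This is impossible.

*Step 2: near some $x_k$ there are few critical values.* Let $V$ be the set of finite critical values of $f^q$, so that $\#V\le Cq$. List its points as $z_1,z_2,\dots$, each as far as possible from the previous ones, and let $r_i$ be that distance ($r_1=\infty$). The set $V_\delta=\{z_i:r_i>\delta\}$ is $\delta$-separated, and every point of $V$ is within $\delta$ of it.

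For $m\ge1$, let $N_m(k)$ count the points of $V_{2^{-5m}s_k}$ in $B(x_k,2^ms_k)$. At most one of them has $r_i>2^{m+1}s_k$. If $z_i$ is counted and $r_i\le2^{m+1}s_k$, then $s_k$ lies in one of $O(m)$ dyadic intervals determined by $r_i$. For each interval, disjointness of the balls leaves at most $C4^m$ possible $k$. Hence $\sum_kN_m(k)\le Cm4^mq$.

By Markov's inequality, some $k$ satisfies both the hypothesis of the lemma and $N_m(k)\le C16^m$ for all $m$. Use the coordinate $(z-x_k)/s_k$. In it, $V\cap B(0,2^m-1)$ is covered by $C16^m$ closed balls of radius $2^{-5m}$. Along a subsequence, $V$ converges to a closed set $\Sigma\subset\mathbb C$ of zero length. So $\mathbb C\setminus\Sigma$ is connected and contains arbitrarily large circles centered at $0$.

*Step 3: convergence off a thin set.* In this coordinate, $f^q$ converges on $B(0,1/4)$ to a translation $z+d$, along a subsequence. On a fixed disk relatively compact in $\mathbb C\setminus\Sigma$, all inverse branches of $f^q$ exist for large $n$. They are univalent, since $f^q(\infty)$ is the center of $\Delta$, which leaves every bounded set in our coordinate by Step 1.

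If such branches converge to $z-d$ on part of the disk, they do so on the whole disk, by Koebe's theorem and the identity theorem. Using chains of disks, we find that $f^q\to z+d$ locally uniformly on the connected open set
$$\Omega=B(0,1/4)\cup\big(\mathbb C\setminus(\Sigma-d)\big).$$

*Step 4: filling in.* Let $\Gamma\subset\mathbb C\setminus\Sigma$ be a large circle, bounding a disk $U$. Near $\Gamma$, let $g$ be the branch of $f^{-q}$ close to $z-d$, and put $g_j=f^{q-j}\circ g$. On any compact subset of $\Omega$, $f^q$ is eventually injective, so the iterates $f^j$, $j\le q$, are injective and finite there. By Koebe's theorem, (1) and Step 1, the Jordan curves $g_j(\Gamma)$ have diameters tending to $0$ in the original coordinate, uniformly in $j$.

We show by induction that $g_j$ extends to $U$ as an inverse branch of $f^j$. Assume this for some $j<q$. Then $g_j(U)$ is the small Jordan domain bounded by $g_j(\Gamma)$. It contains at most one critical value of $f$, and its boundary contains none. So the components of its preimage are Jordan domains. One of them is bounded by $g_{j+1}(\Gamma)$, on which $f$ is injective. This component is mapped conformally, so $g_{j+1}$ extends. The extension is finite, as in Step 3.

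Thus $g$ extends to $U$, and it tends to $z-d$ there by the maximum principle. As $U$ is arbitrarily large, we can iterate $g$ ten times. For every $R$, the ball $B(x_k,Rs_k)$ is therefore eventually $10q$-regular. Lemma 5 concludes. ∎

In the rest of this part, $\Psi,E,H$ refer to the maximal chart $\psi_n$. Write
$$\Pi E=\sum_{m\ge1}\gamma_me^{imw},\qquad M(y)=\sup_{\operatorname{Im}w=y}|E|.$$
The relation $F_qF_j=F_jF_q$ reads $E(F_jw)-E(w)=u_j(w+\eta+E(w))-u_j(w)$. By (1) and Cauchy's estimate, we may replace $F_jw$ by $w+2\pi jp_n$ at the cost $Ce^{-y}(M(y-2)+\alpha)$. Averaging over $j$ gives
$$|E-\Pi E|\le Ce^{-y}\big(M(y-2)+\alpha\big)\qquad(y>C).\tag{4}$$

The next lemma is a uniform version of Fatou's theorem that each cycle of petals attracts a critical point.

**Lemma 7 (petals).** *Every sequence $n\to\infty$ with $\alpha_n\to0$ has a subsequence along which, for some $\mu\le\nu$, $\gamma_\mu$ has a nonzero limit.*

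**Proof.** Assume that every $\gamma_m$ converges. Let $\mu\le\infty$ be the first index with a nonzero limit, and put $M_\infty=\limsup_nM$.

If $\mu=\infty$, then (4) gives $M_\infty(y)\le Ce^{-y}M_\infty(y-2)$. So $M_\infty$ decays faster than any exponential, and it vanishes by the three lines theorem. Then $(f^q)'\circ\Psi=(\Psi'\circ H)H'/\Psi'$ tends to $1$ uniformly on $y\geq L-1$. This contradicts Lemma 6, since $t=t_n$.

So $\mu<\infty$. Let $\gamma=\lim\gamma_\mu$. Applying (4) $\mu$ times, we may assume that $H$ converges locally uniformly to
$$H_\infty(w)=w+\gamma e^{i\mu w}+O(e^{-(\mu+1)y}).$$
We may also assume that $(\Psi-\Psi(iL))/\Psi'(iL)$ converges to a univalent map $\Psi_\infty$ on $y>0$.

The function $Z=ie^{-i\mu w}/(\mu\gamma)$ satisfies $Z\circ H_\infty=Z+1+O(e^{-y})$. For large $Z_0$, the components $\mathcal P_k$ of $\{\operatorname{Re}Z>Z_0\}$ are forward invariant under $H_\infty$. On them, $Z\circ H_\infty^N/N\to1$ locally uniformly. The petal $\mathcal P_k$ lies in a strip $|\operatorname{Re}w-\xi_k|<\pi/(2\mu)$, where $\xi_k=\xi_0+2\pi k/\mu$.

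Let $S_k$ be the set of $w$ with $y>C$ and $\operatorname{dist}(\operatorname{Re}w,\xi_k+2\pi\mathbb Z)<\pi/\mu$. The sets $S_0,\dots,S_{\mu-1}$ are disjoint. For $Z_0$ large, (1) shows that for any compact $\mathcal K\subset\mathcal P_k$, any $N$ and all large $n$,
$$f^j(\Psi(\mathcal K))\subset\Psi(S_k)\qquad(0\le j\le Nq).\tag{5}$$

*Claim: for each $k$, there are $\mathcal K\subset\mathcal P_k$ and $N$ such that $\Psi(\mathcal K)$ contains a critical value of $f^{Nq}$ for infinitely many $n$.*

Suppose not. Let $f_\infty=\Psi_\infty H_\infty\Psi_\infty^{-1}$, and fix $w\in\mathcal P_k$ and an arc in $\mathcal P_k$ from $w$ to $H_\infty(w)$. For large $N$, the petal contains a closed disk of fixed radius about $H_\infty^N(w)$. The image of the arc under $H_\infty^N$ has diameter tending to $0$. For $n$ large in terms of $N$, the inverse branch of $f^{Nq}$ leading back to $\Psi(w)$ is univalent on the $\Psi$-image of that disk.

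Apply Koebe's theorem and let $n\to\infty$. With $x=\Psi_\infty(w)$, we get
$$\frac{f_\infty'(x)}{f_\infty'(f_\infty^Nx)}=\frac{(f_\infty^N)'(x)}{(f_\infty^N)'(f_\infty x)}\longrightarrow1\qquad(N\to\infty).$$
Also $f_\infty'(f_\infty^Nx)\to1$, by tameness and the form of $H_\infty$. So $f_\infty'=1$ on $\Psi_\infty(\mathcal P_k)$, and $\Psi_\infty\circ H_\infty-\Psi_\infty$ is constant on $y>C$. The constant is $0$, because $|\Psi_\infty'(iy)|\le Ce^{y/100}$. Hence $H_\infty=\mathrm{id}$, a contradiction.

Apply the claim to $k=0,\dots,\mu-1$ in turn, passing to subsequences. We obtain compact sets $\mathcal K_k\subset\mathcal P_k$, an integer $N$, and critical points $c_k$ of $P$ independent of $n$, such that
$$P^{j_k}(c_k)\in\Psi(\mathcal K_k)\quad\text{for some } j_k\le N\ell q .$$
By (1) the orbit of $c_k$ has at least $q$ points, so it is infinite.

Suppose that $c_k=c_{k'}$ and $j_k\le j_{k'}$. By (5) and Lemma 3(b), $\ell$ divides $j_{k'}-j_k$. Then (5) shows that $\Psi(S_k)$ meets $\Psi(S_{k'})$, so $k=k'$. Thus $\mu\le\nu$. ∎

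We now compare two consecutive levels. Let $\Psi_-$ and $\Psi_+$ be the lifts of $\psi_n$ and $\psi_{n+1}$, both at depth $t_{n+1}$ and with $q=q_n$. Thus $\Psi_-(w)=\Psi(w+i\log(1/\sigma))$. By Lemma 2, on $y>C$,
$$\Psi_+=\Psi_-\circ(\mathrm{id}+v),\qquad|v|\le Ce^{-y},\qquad\Pi v=\sum_{m\ge1}v_me^{imw}.$$
Write (1) for both charts. For $0\le j\le q$ this gives
$$v(w+\tau_j)-v(w)=u_j\big(w+v(w)+i\log(1/\sigma)\big)+O(\alpha e^{-y/\alpha}).\tag{6}$$
Averaging over $j<q$ and using (2), we get
$$|v-\Pi v|\le C\sigma e^{-y}.\tag{7}$$

**Theorem 1.** *For all large $n$, we have $c\,\alpha_n\le\sigma_n\le C\alpha_n^{1/\nu}$. If moreover $\alpha_n\le c$, then $\max_{m\le\nu}|v_m|\ge c$.*

**Proof.** In view of (2) and $\sigma\le1$, we need only exclude sequences $n\to\infty$, $\alpha_n\to0$, along which $\sigma^\nu/\alpha\to\infty$ or $\max_{m\le\nu}|v_m|\to0$. Take $\mu$ from Lemma 7, and put $E_-(w)=E(w+i\log(1/\sigma))$.

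For $j=q$, (6) reads
$$E_-(w+v(w))=v(w+\eta)-v(w)+O(\alpha e^{-y/\alpha}).\tag{8}$$
So $|E_-|\le C\alpha$ on $y>C$. The coefficient of $e^{i\mu w}$ in $E_-$ is $\gamma_\mu\sigma^\mu$. Hence $\sigma^\nu\le\sigma^\mu=O(\alpha)$, which excludes the first case.

In the second case we thus have $\sigma\to0$. By (7) we may assume that $v$ converges, uniformly on $y\geq C$, to a function $v_\infty=O(e^{-(\nu+1)y})$. By (8), $E_-/\eta$ converges uniformly to $v_\infty'\circ(\mathrm{id}+v_\infty)^{-1}=O(e^{-(\nu+1)y})$. So $\gamma_m\sigma^m=o(\alpha)$ for $m\le\nu$. In particular $\sigma^\nu=o(\alpha)$.

For fixed $T$, put $y_T=\log(1/\sigma)-T$. On $y=y_T$ we then have $\Pi E=o(\alpha)$, and (4) gives
$$M(y_T)\le o(\alpha)+C_T\,\sigma M(y_{T+2}).$$
Iterate this $\nu$ times and use $M(y_T)\le C_T\sigma$. We find $M(y_T)=o(\alpha)$. Lemma 4 now gives $t_{n+1}\ge t_{n+1}+(T-C)/q$, which is absurd for large $T$. ∎

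Summing over the levels, and using $t_n\to0$, we get
$$T_n/\nu-C/q_{n+1}\le t_{n+1}\le T_n+C/q_{n+1}.$$
In particular $T_n$ is finite, which is the known Brjuno condition. Put
$$X_n=e^{-q_nt_{n+1}},\qquad Y_n=e^{-q_nt_n}=\sigma_nX_n .$$
Then
$$cA_n\le X_n\le CA_n^{1/\nu}.\tag{9}$$

# Part 2. Regularity of the boundary

A Jordan curve is a *$C^{k-1,1}$ curve* if it is locally the graph of a function whose derivative of order $k-1$ is Lipschitz. It is *asymptotically conformal* if $(|x-z|+|z-x'|)/|x-x'|\to1$ as $|x-x'|\to0$, uniformly for $z$ on the smaller arc from $x$ to $x'$. It is *asymptotically smooth* if it is rectifiable and the length of this arc is uniformly asymptotic to $|x-x'|$. Such a curve is chord-arc. Regularity of $\phi$ always means regularity on $\overline{\mathbb D}$.

**Theorem 2.** *Assume $\nu=1$. For instance, $\Delta$ may be any Siegel disk of a quadratic polynomial.*

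1. *$\partial\Delta$ has finite length if and only if $\sum A_n^2<\infty$.*
2. *For an integer $k\ge1$, $\partial\Delta$ is a $C^k$ curve if and only if $\sum q_n^{k-1}A_n<\infty$.*
3. *For a non-integer $s>1$, $\phi$ is $C^s$ if and only if $\sup q_n^{s-1}A_n<\infty$.*

**Theorem 3.** *Let $\Delta$ be any Siegel disk of a rational map.*

1. *$\partial\Delta$ is an asymptotically conformal Jordan curve if and only if $A_n\to0$.*
2. *Either $\phi'$ has a finite angular limit almost nowhere, or $\partial\Delta$ is an asymptotically smooth Jordan curve. The first case holds whenever $\partial\Delta$ contains a critical point.*
3. *For an integer $k\ge1$, the following are equivalent: $\phi$ is $C^{k-1,1}$; $\phi$ is $C^k$; $\partial\Delta$ is a $C^{k-1,1}$ curve; $\partial\Delta$ is a $C^k$ curve.*

The last statement settles the question at the end of [BC]. In the first case of statement 2, $\phi$ is twisting almost everywhere, by McMillan's theorem [P2, Ch. 6].

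We will use Pommerenke's theorems [P1]. If $\Delta$ is a Jordan domain, its boundary is asymptotically conformal if and only if $b$ is in the little Bloch space $\mathcal B_0$, that is, $(1-|z|)b'(z)\to0$ as $|z|\to1$. It is asymptotically smooth if and only if $b\in\mathrm{VMOA}$. We write $\mathrm D=z\,d/dz$.

**Lemma 8.** *If $(1-|z|)b'(z)$ has angular limit $0$ almost everywhere, then $X_n\to0$.*

**Proof.** The lift $\Phi$ of $\phi$ at depth $0$ satisfies $\Phi''/\Phi'=i(1+\mathrm Db)/q$. By Egorov's theorem, this tends to $0$ uniformly on $B(w_k,8)$ for at least $q/2$ indices $k$. Since $(f^q)'(\Phi(w))=\Phi'(w+\eta)/\Phi'(w)$, Lemma 6 applies to the chart $\phi$. It gives $Y_n\to0$.

Suppose that $X_n\ge c$ along a subsequence. Then $\sigma\to0$, and $\alpha\to0$ by (2). By (7) and Theorem 1, we may assume that $v$ converges uniformly to a nonzero function $v_\infty$, which vanishes at $i\infty$.

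Let $\Phi_+$ be the lift of $\phi$ at depth $t_{n+1}$. As $qt_{n+1}$ is bounded, Lemma 2 at level $n+1$ gives $\Phi_+=\Psi_+\circ(\mathrm{id}+O(\alpha))$ on some fixed half-plane $y>C'$. Moreover $\Psi_-''/\Psi_-'\to0$, because $\sigma\to0$. Hence $\Phi_+''/\Phi_+'$ converges uniformly to the nonzero $2\pi$-periodic function $v_\infty''/(1+v_\infty')$. So $(1-|z|)b'$ has angular limit $0$ at no point, a contradiction. ∎

Now assume $X_n\to0$. Fix a large constant $K$, and let $\mathcal N$ be the set of large $n$ with $q_{n+1}\ge Kq_n$. This set is infinite, since otherwise (2) would give $t_{n+1}=O(1/q_{n+1})$. For $m\in\mathcal N$, let $m'$ be the next element of $\mathcal N$.

**Lemma 9 (lacunary expansion).** *We have*
$$b(z)=b_*(z)+\sum_{n\in\mathcal N}\big(Q_n(z^{q_n})+e_n(z)\big),$$
*where $b_*$ and the $e_n$ are holomorphic near $\overline{\mathbb D}$, and $Q_n$ is a polynomial of degree at most $\nu$ with $Q_n(0)=0$. The sum $a_n$ of the moduli of the coefficients of $Q_n$ satisfies*
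$$cX_n^\nu\le a_n\le CX_n .$$
*For every integer $k\ge0$ and every real $s\ge0$,*
$$|\mathrm D^ke_n(z)|\le o(q_n^ka_n)\,|z|^{q_n}\ \text{ on }\mathbb D,\qquad\sum_{m<n<m'}q_n^sX_n=o(q_m^sa_m).\tag{10}$$

**Proof.** Let $\delta_n=\log(\psi_{n+1}'/\psi_n')$. It vanishes to order $q_n$ at $0$, and $b=\log(\psi_{n_0}'/\phi'(0))+\sum_{n\ge n_0}\delta_n$, where $n_0=\min\mathcal N$. In the coordinate of Theorem 1 we have $e^{iw}=X_nz^q$ and
$$\delta_n=\log(1+v')+\log\frac{\Psi_-'(w+v)}{\Psi_-'(w)} .$$
We estimate this on the circle $|z|=e^{1/q}$, which is the line $y=\log(1/X_n)-1$. Near this line, $\Psi_-''/\Psi_-'\to0$ and $v=O(X_n)$.

If $n\notin\mathcal N$, then $X_n=O(Y_n)$ by (2), so $\delta_n=O(Y_n)$.

If $n\in\mathcal N$, put $Q_n(u)=\sum_{m\le\nu}imv_mX_n^mu^m$. Theorem 1 gives the bounds on $a_n$. By (7), near our line,
$$v=\sum_{m\le\nu}v_me^{imw}+O(X_n^{\nu+1}+Y_n).$$
Hence $\delta_n-Q_n(z^{q})=o(a_n)+O(Y_n)$ on the circle. Split this difference into two constant multiples of itself, $e_n'=o(a_n)$ and $e_n''=O(Y_n)$.

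Let $m\in\mathcal N$ and $m<n\le m'$. By (2), $t_{m+1}-t_n=O(1/q_{m+1})$, and this is at most $t_{m+1}/2$ for large $m$. So $Y_n\le X_m^{q_n/2q_m}$. The ratios $q_n/q_m$ grow geometrically and are at least $K\ge4(\nu+1)$. Therefore
$$\sum_{m<n\le m'}(q_n/q_m)^sY_n=O(X_m^{\nu+1})=o(a_m).$$
This gives the second estimate in (10).

Put $e_m=e_m'+\sum_{m<n<m'}\delta_n+e_{m'}''$, and include $e_{n_0}''$ in $b_*$. A function bounded by $\epsilon$ on $e^{1/q}\mathbb D$ has $\mathrm D^k$ bounded by $k!\,q^k\epsilon$ on $\mathbb D$. With the Schwarz lemma, this gives the first estimate in (10). ∎

Such a series obeys the classical theorems on lacunary series, due to Sidon and Zygmund [Z]. We check that the errors $e_n$ do no harm. All indices below are in $\mathcal N$, and $K$ is large in terms of $\nu$.

**Lemma 10.** *Assume $X_n\to0$. Then $b\in\mathcal B_0$, and the following hold.*

*(a) If $s\ge0$ and the Taylor coefficients of $b$ are $O(j^{-s})$, then $a_n=O(q_n^{-s})$. Conversely, if $s>0$ is not an integer and $a_n=O(q_n^{-s})$, then $b$ is $C^s$.*

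*(b) If $k\geq0$ and $\operatorname{Re}(\omega\mathrm D^kb)$ is bounded above for some $|\omega|=1$, then $\sum q_n^ka_n<\infty$. Conversely, if this sum is finite, then $b$ is $C^k$.*

*(c) If $b$ has finite angular limits almost everywhere, then $\sum a_n^2<\infty$. Conversely, if this sum is finite, then $b\in\mathrm{VMOA}$.*

**Proof.** By Lemma 9,
$$M_k(y):=\max_{|z|=e^{-y}}|\mathrm D^kb|\le C_k+C_k\sum q_n^ka_ne^{-q_ny}.$$
As $a_n\to0$, this gives $yM_1(y)\to0$, so $b\in\mathcal B_0$.

If $a_n=O(q_n^{-s})$, then $M_k(y)=O(y^{s-k})$ for $k>s$. This is the Hardy–Littlewood criterion for $C^s$. The converse in (b) follows from uniform convergence. For the converse in (c), we have
$$\int_0^1yM_1(y)^2dy\le C+C\sum_{m,n}\frac{q_mq_n}{(q_m+q_n)^2}a_ma_n\le C+C\sum a_n^2 .$$
So $(1-|z|)|b'|^2\,dA$ is a vanishing Carleson measure, and $b\in\mathrm{VMOA}$. It remains to prove the three direct statements.

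(a) Fix an integer $k\ge s+1$, and let $1\le j\le\nu$. The coefficient of $z^{jq_n}$ in $b$ is that of $u^j$ in $Q_n$, plus contributions from $b_*$ and from the $e_m$ with $m\le n$. By (10), the numbers $x_n=q_n^sa_n$ therefore satisfy
$$x_n\le C+\sum_{m\le n}\epsilon_mx_m\,q_m/q_n,\qquad\epsilon_m\to0 .$$
Since $\sum_{m\le n}q_m/q_n\le2$, they are bounded.

(b) A holomorphic function whose real part is bounded above has bounded Taylor coefficients. By (a), $x_n=q_n^ka_n$ is bounded. Write $\omega\mathrm D^k[Q_n(z^{q_n})]=R_n(z^{q_n})$. The polynomial $R_n$ has degree at most $\nu$ and no constant term, and the moduli of its coefficients have sum at least $x_n$. By compactness, $\operatorname{Re}R_n\ge c_\nu x_n$ on an arc of the unit circle of length $c_\nu$.

As $K$ is large, nested arcs give a point $z_0$ of the circle with $\operatorname{Re}R_n(z_0^{q_n})\ge c_\nu x_n$ for all $n$. Evaluate at $z=e^{-1/q_N}z_0$. The terms with $n>N$ contribute $O(1)$. For $n\le N$, replacing $z$ by $z_0$ in $R_n(z^{q_n})$ costs $O(q_n/q_N)$. With (10), we get
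$$\operatorname{Re}(\omega\mathrm D^kb(z))\ge\frac{c_\nu}2\sum_{n\le N}x_n-O(1).$$

(c) By the Marcinkiewicz–Zygmund theorem [Z, Ch. XIV], at almost every $z_0$ the integral of $|b'|^2$ over each Stolz angle is finite. Fix such a point. Let $S_n$ be the maximum of $|\mathrm Db|$ on the arc $\{z_0e^{(-1+ix)/q_n}:|x|\le\pi\}$. By the mean value inequality, $\sum(S_n/q_n)^2<\infty$.

On this arc, $z^{q_n}$ runs through the whole circle of radius $1/e$. Move finitely many terms of the expansion into $b_*$. Then (10) gives
$$a_n\le C_\nu\frac{S_n+C}{q_n}+C_\nu\sum_{m\ne n}\frac{q_m}{q_n}e^{-q_m/q_n}a_m .$$
For large $K$, the nonnegative matrix in the last term has row and column sums at most $1/2$. So it has norm at most $1/2$ on $\ell^\infty$ and on $\ell^2$. Iterating the inequality, and using that $(a_n)$ is bounded, gives $(a_n)\in\ell^2$. ∎

*Proof of Theorem 3.*

1. If $A_n\to0$, then $b\in\mathcal B_0$ by (9) and Lemma 10. So $|\phi'|^{\pm1}=O((1-|z|)^{-\epsilon})$ for every $\epsilon>0$, and $\phi$ extends continuously to $\overline{\mathbb D}$. Suppose that $\phi(z_1)=\phi(z_2)$ with $|z_1|=|z_2|=1$. Applying the iterates of $f$ gives $\phi(zz_1)=\phi(zz_2)$ on the circle, hence on the disk. So $z_1=z_2$, and $\Delta$ is a Jordan domain. Its boundary is asymptotically conformal by [P1]. The converse follows from [P1], Lemma 8 and (9).

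2. We have $\lambda\phi'(\lambda z)=f'(\phi(z))\phi'(z)$. So the set where $\phi'$ has a finite angular limit is forward invariant under the rotation, and it has zero or full measure. In the second case the limit is almost everywhere nonzero, by Privalov's theorem. Then $b$ has finite angular limits almost everywhere, and Lemma 8 applies by Cauchy's estimate. By Lemma 10(c), $\sum a_n^2<\infty$ and $b\in\mathrm{VMOA}$. By statement 1 and [P1], the boundary is an asymptotically smooth Jordan curve.

   In this case no boundary point $\phi(z_0)$ is critical. Otherwise $|f'(\phi(rz_0))|=O((1-r)^{1/2})$, whereas $|f'(\phi(z))|=|\phi'(\lambda z)/\phi'(z)|\ge c(1-|z|)^{1/4}$.

3. Each of the four conditions implies $\phi'\in H^1$. So we are in the second case above, and $X_n\to0$. We show that each condition is equivalent to
$$\sum_{n\in\mathcal N}q_n^{k-1}a_n<\infty.\tag{11}$$
If (11) holds, then $b$ is $C^{k-1}$. So $\phi$ is a $C^k$ embedding of $\overline{\mathbb D}$, and all four conditions hold. It remains to deduce (11) from the two $C^{k-1,1}$ conditions.

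   Assume that $\phi$ is $C^{k-1,1}$. Then $\operatorname{Re}b$ is bounded above, so $b$ is continuous on $\overline{\mathbb D}$ by Lemma 10(b). Thus $\phi'$ is bounded away from $0$, and $\mathrm D^{k-1}b$ is bounded. Lemma 10(b) gives (11).

   Assume that $\partial\Delta$ is a $C^{k-1,1}$ curve. Up to a constant and modulo $2\pi$, its tangent angle at $\phi(e^{ix})$ is $x+\operatorname{Im}b(e^{ix})$.

   If $k=1$, this angle stays locally in an interval of length less than $\pi$, modulo $2\pi$. A VMO function on an interval has connected essential range, so $\operatorname{Im}b$ is bounded.

   If $k\ge2$, the Kellogg–Warschawski theorem [P2, Ch. 3] shows that arclength is a $C^{k-1}$ function of $x$. The tangent angle is a $C^{k-2,1}$ function of arclength. So $\operatorname{Im}((i\mathrm D)^{k-1}b)$ is bounded.

   In both cases Lemma 10(b) gives (11). ∎

*Proof of Theorem 2.* Each arithmetic condition implies $A_n\to0$. Each regularity condition implies $\phi'\in H^1$ (for finite length, see [P2, Ch. 10]), and so it implies $A_n\to0$ by Theorem 3. Thus Lemma 9 applies in all cases.

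As $\nu=1$, (9) shows that $X_n$ is comparable to $A_n$, and so is $a_n$ for $n\in\mathcal N$. By the second estimate in (10), the indices outside $\mathcal N$ do not affect any of the three criteria. Statement 1 is then Lemma 10(c), and statement 2 is (11).

If $\phi$ is $C^s$ with $s>1$, then $\phi'$ has no zero on $\overline{\mathbb D}$, as seen above. So $b$ is $C^{s-1}$, and its Taylor coefficients are $O(j^{1-s})$. Statement 3 follows from Lemma 10(a). ∎

*Examples.*

Given numbers $L_n\to\infty$, choose the partial quotients of $\theta$ inductively, so that $q_{n+2}/q_{n+1}$ is within a factor $2$ of $\exp(L_nq_{n+1}/q_n)$. Then
$$q_nT_n=L_n+q_n\sum_{j>n}L_j/q_j+O(\alpha_n).$$
The ratios $q_{n+1}/q_n$ grow like a tower of exponentials. For the choices of $L_n$ below, $\theta$ is therefore a Brjuno number and $A_n\sim e^{-L_n}$. Let $\Delta$ be the Siegel disk of $e^{2\pi i\theta}z+z^2$.

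- For $L_n=a\log n$ with $a>1$, the boundary is a $C^1$ curve, and $\phi$ is $C^s$ for no $s>1$.
- For $L_n=a\log n$ with $1/2<a\le1$, the boundary is a chord-arc curve but not a Lipschitz curve.
- For $L_n=a\log n$ with $0<a\le1/2$, the boundary is an asymptotically conformal curve of infinite length, twisting almost everywhere.
- For $L_n=(s-1)\log q_n$ with $s>1$ not an integer, $\phi$ is $C^s$, and is $C^{s'}$ for no $s'>s$.

**Remark.** For $\nu\ge2$, the same proof shows that the conditions of Theorem 2 are sufficient with $A_n^{1/\nu}$ in place of $A_n$, and necessary with $A_n^{\nu}$. When $A_n$ does not tend to $0$, we have shown that $\phi$ is twisting almost everywhere. We do not determine its Hölder exponent in that range, which would require control of the resonant terms when they are not small.
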